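\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Almost sure well-posedness of periodic gKdV]{Almost Sure Local Well-posedness of Periodic Generalized KdV Equations Down to $L^2(\mathbb T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic equation $u_t+u_{xxx}=\partial_xF(u)$, with an arbitrary smooth $F$, is almost surely locally well-posed for Gaussian data with Fourier coefficients of size $|n|^{-\alpha}$, for every $\alpha>\frac12$. This is the entire range in which such data are functions, and it reaches half a derivative below the deterministic theory. For powers of degree at least four, earlier results required at least $\alpha>\frac{15}{16}$.
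\end{abstract}

\maketitle

\section{Introduction}

We study the generalized Korteweg--de Vries (gKdV) equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{gkdv}
\left|\begin{array}{l}u_t+u_{xxx}=\partial_xF(u)\\ u|_{t=0}=u_0,\end{array}\right.
\end{equation}
where $u$ and $F\in C^\infty(\R)$ are real. The datum is the random series
\begin{equation}\label{data}
u_0(x)=\sum_{n\in\Z}a_ng_ne^{inx},\qquad a_{-n}=\overline{a_n},\qquad |a_n|\lesssim\jb n^{-\alpha}.
\end{equation}
Here $(g_n)_{n\ge0}$ are independent standard Gaussians, real for $n=0$ and complex otherwise, and $g_{-n}=\overline{g_n}$. If $a_n=\jb n^{-\alpha}$, then almost surely $u_0\in H^s$ exactly for $s<\alpha-\frac12$. The Gibbs measure corresponds to $\alpha=1$.

The deterministic theory stops at $H^{1/2}$. After the work of Bourgain \cite{B93} and Staffilani \cite{St}, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained local well-posedness in $H^s$, $s\ge\frac12$, for polynomial $F$. They also showed that the solution map fails to be analytic below this exponent when $\deg F\ge3$. Hu and Li \cite{HL} treated general smooth $F$ for $s>\frac12$. The quadratic and cubic equations are integrable and are well-posed in $L^2$ \cite{B93,KT}, but no such theory is available for other nonlinearities.

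For random data, Bourgain \cite{B94} constructed the Gibbs dynamics of the two integrable equations. Richards \cite{Ri} proved almost sure well-posedness for $F=u^4$ and $\alpha=1$. Oh, Richards and Thomann \cite{ORT} constructed Gibbs solutions for all powers, without uniqueness, and pointed out that no probabilistic local theory uniform in the power was known. Chapouto and Kishimoto \cite{CK} then proved deterministic well-posedness for $F=\pm u^k$ in Fourier--Lebesgue spaces that carry the Gibbs measure. Their exponents \cite[Remark 1.3]{CK} cover \eqref{data} when
\[
\alpha>1-\frac1{4\max(k-1,4)}.
\]
To our knowledge this is the best result so far for $k\ge4$. It is never better than $\alpha>\frac{15}{16}$, and the gain over $\alpha=1$ disappears as $k\to\infty$.

The situation is different for the Schr\"odinger equation with a gauge invariant power. There the random tensor theory of Deng, Nahmod and Yue \cite{DNY} covers the whole probabilistically subcritical range; see Luo \cite{Luo} for recent progress on non-algebraic powers. Those nonlinearities contain no derivative. We obtain the full range of function-valued data for \eqref{gkdv}, and for all smooth $F$ at once.

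Fix a bounded, even, compactly supported real function $\varrho$ with $\varrho(y)=1+O(|y|)$, for instance $\mathbf 1_{[-1,1]}$.

\begin{theorem}\label{main}
Let $\alpha>\frac12$ and $0\le s<\alpha-\frac12$. With probability one, the following holds for every real $F\in C^\infty(\R)$. There is $T>0$ such that, for all integers $\Lambda\ge1$, the smooth solution $u_\Lambda$ of gKdV with datum $\varrho(D/\Lambda)u_0$ exists on $[-T,T]$. As $\Lambda\to\infty$, it converges uniformly and in $C([-T,T];H^s(\T))$ to a distributional solution $u$ of \eqref{gkdv}.

Two choices of $\varrho$ almost surely give the same $u$ near $t=0$. If $F$ is a polynomial, there is $c>0$ such that for each small $T$ the conclusion holds on $[-T,T]$ outside an event of probability at most $\exp(-T^{-c})$.
\end{theorem}

The range is optimal. If $a_n=\jb n^{-\alpha}$ with $\alpha\le\frac12$, then almost surely $u_0\notin L^1$ \cite[Chapter 5]{Kah}, so $F(u_0)$ is undefined. We make no claim about renormalized equations in that range. As in \cite{DNY}, the solution is unique in the sense that it is the limit of the regularized solutions.

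The proof has three parts. First, we remove the interactions of one high frequency with several low ones, which have no smoothing. Following McConnell and Oh \cite{MO}, we use a normal form that is restricted in modulation, together with a weight that changes form at high modulation. The substitution of the equation into a factor of high modulation goes back to Bourgain \cite{B97} and was used in \cite{Ri}.

Second, as $\alpha\downarrow\frac12$ we need iterates of arbitrarily high order, and each vertex of each Feynman diagram loses a derivative. Lemma~\ref{count} recovers all these derivatives, on an arbitrary graph and at arbitrary scales. It is the main new estimate. Counting on graphs by removing edges is in the spirit of Deng and Hani \cite{DH}, but our potential function and the treatment of the cubic dispersion are different.

Third, we expand the solution until the unexpanded factors either have very low frequency or sit under so many vertices that the term is smooth. This is a high order form of the paracontrolled ansatz \cite{GIP,DNY}. With our stopping rule it needs only second moments, and no random matrix estimates.

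Section~\ref{sec:not} fixes notation, and Section~\ref{sec:sp} introduces the spaces and a polynomial approximation of $F$. Section~\ref{sec:set} carries out the normal form. Section~\ref{sec:est} proves the multilinear estimates, and Section~\ref{sec:pf} proves the theorem.

\section{Notations}\label{sec:not}

We write $\jb y=(1+y^2)^{1/2}$, and $\mathbf P_0$ is the mean in $x$. The symbols $\lesssim,\sim,\ll$ have their usual meaning, and $c,C$ are positive constants that may change from line to line. The \emph{size} of an integer $y$ is the dyadic number $N$ with $N\le\jb y<2N$.

We work with functions that are also $2\pi$-periodic in time. For $\xi=(n,\sigma)\in\Z^2$ put
\[
\e_\xi=e^{i(nx+(n^3+\sigma)t)},\qquad v=\sum_\xi\tilde v(\xi)\e_\xi,\qquad[\xi]=\jb n+|\sigma|^{1/3}.
\]
We call $n$ the frequency and $\sigma$ the modulation. The operator $\cL=\partial_t+\partial_x^3$ has symbol $i\sigma$, and
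\begin{equation}\label{phi}
\e_{\xi_1}\cdots\e_{\xi_k}=\e_{(n_0,\phi)},\qquad n_0=\sum_{j=1}^kn_j,\qquad\phi=\sum_{j=1}^k(n_j^3+\sigma_j)-n_0^3.
\end{equation}
Let $\sum_N\varphi_N=1$ be a dyadic partition of unity, where $\varphi_N$ is a function of $[\xi]$, supported in $N/2\le[\xi]\le2N$, with Lipschitz constant $O(1/N)$. The corresponding multiplier is also written $\varphi_N$.

Fix $s_0\in(s,\alpha-\frac12)$ and set
\[
\epsilon=\frac{\min(1,s_0-s)}{100},\quad\theta=\frac\epsilon{24},\quad\delta=\frac\epsilon8,\quad\kappa=\frac\delta4,\quad\nu=\frac\delta{24},\quad A=\alpha+7.
\]

The following quantity measures the gain available at an interaction. Consider a list of frequencies and a list of modulations, some of the latter being marked as \emph{loose}.
\begin{itemize}
\item A frequency $n$ is \emph{simply paired} if exactly one other frequency in the list has absolute value $|n|$, and that one equals $-n$.
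\item A loose modulation $\lambda$ is \emph{dominant} if $|\lambda|\ge n^2$ for all frequencies $n$, and $|\lambda|\ge4\jb\sigma$ for all other modulations $\sigma$.
\end{itemize}
The \emph{gain} $G$ is the largest of the following numbers: $1$; $|n|$, for $n$ not simply paired; $|\sigma|^{1/2}$, for any modulation $\sigma$; and $|\lambda|^{3/4}$, for $\lambda$ dominant.

\section{Functional spaces}\label{sec:sp}

We use the norms
\[
\|v\|_{X}=\|\jb{D_x}^sv\|_{C^\nu(\T^2)},\qquad\|v\|_{\mathcal H^a}=\big\|[\xi]^a\tilde v(\xi)\big\|_{\ell^2}.
\]
Then $\mathcal H^A\subset X\subset C^\nu(\T^2)\cap C_tH^s_x$ and $\mathcal H^A\subset C_tH^4_x$.

Let $\psi\in C^\infty(\T)$ be real, with mean one, and vanish on $[-2,2]$. Let $\chi$ be a smooth real bump supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and put $\chi_T(t)=\chi(t/T)$ for $T\le1$. Define
\[
\cP\e_{(n,\phi)}=\e_{(n,\phi)}\quad(\phi\ne0),\qquad\cP\e_{(n,0)}=(1-\psi(t))\e_{(n,0)}.
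\]
Let $\cI f$ solve $\cL\cI f=\cP f$ with zero initial value. It is periodic in time, and for $|t|\le2$ it is the usual Duhamel integral. These operators preserve $n$. We write their matrix entries as functions of the output modulation $\sigma$ and the input modulation $\phi$.

\begin{lemma}\label{lin}
With $\lambda=\sigma-\phi$,
\begin{align*}
|\cI(\sigma,\phi)|&\lesssim\jb\sigma^{-1}\jb\lambda^{-1},&|(\cI\chi_T)(\sigma,\phi)|&\lesssim T^\theta\jb\sigma^{-1}\jb\lambda^{2\theta-1},\\
|(\cP-1)(\sigma,\phi)|&\lesssim\jb\sigma^{-10}\jb\lambda^{-2},&|(\cP\chi_T)(\sigma,\phi)|&\lesssim T^\theta\jb\lambda^{\theta-1}.
\end{align*}
\end{lemma}

\begin{proof}
For $\phi\neq0$ we have $\cI\e_{(n,\phi)}=(\e_{(n,\phi)}-\e_{(n,0)})/(i\phi)$. For $\phi=0$ we get $\e_{(n,0)}$ times a fixed smooth function of $t$. This gives the left column. The right column follows by convolution with $|\widehat{\chi_T}(\lambda)|\lesssim T\jb{T\lambda}^{-1}\lesssim T^\theta\jb\lambda^{\theta-1}$.
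\end{proof}

The gauged nonlinearity is $\cN(v)=\partial_x\big(F(v)-v\,\mathbf P_0F'(v)\big)$. At each scale we replace it by a polynomial with slowly varying coefficients.

\begin{lemma}\label{taylor}
There are integers $J,J'$, independent of $F$, and real functions $b_{j,N}=b_{j,N}(v)$, $0\le j\le J$, such that for real $v\in X$
\begin{equation}\label{poly}
\cN(v)=\sum_N\varphi_N\Big[N^{-1}b_{0,N}+\sum_{j=1}^J\partial_x\big(b_{j,N}v^j-jv\,\mathbf P_0(b_{j,N}v^{j-1})\big)\Big].
\end{equation}
For $j\ge1$, the spectrum of $b_{j,N}$ lies in $[\xi]\lesssim N^\kappa$. On the ball $\|v\|_X\le R$, $R\ge1$, the maps $v\mapsto N^{-\kappa}b_{j,N}(v)\in\mathcal H^A$ are bounded and Lipschitz, with constants at most $CR^C\|F\|_{C^{J'}([-CR,CR])}$. They are linear in $F$. If $F$ is a polynomial, they are polynomials in $v$ of degree at most $\deg F$.
\end{lemma}

\begin{proof}
Let $\Pi_M$ be a smooth truncation to space-time Fourier modes of length $O(M)$. Put $M=N^{\kappa/2A}$ and $\bar v=\Pi_Mv$, so that $\|v-\bar v\|_\infty\lesssim M^{-\nu}$. Write the Taylor polynomial of $F$ at $\bar v$ as
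\[
\sum_{i=0}^J\frac{F^{(i)}(\bar v)}{i!}(y-\bar v)^i=\sum_{j=0}^JH_j(\bar v)y^j.
\]
At $y=v$, it and its $y$-derivative approximate $F(v)$ and $F'(v)$ uniformly within $O(M^{-\nu J})$. Since $\|\nabla^aH_j(\bar v)\|_\infty\lesssim M^a$, replacing $H_j(\bar v)$ by $\Pi_{M^2}H_j(\bar v)$ costs $O(M^{-a})$. Choose $J$ and $a$ so that both errors are $O(N^{-A-4})$.

For $j\ge1$ set $b_{j,N}=\Pi_{M^2}H_j(\bar v)$. Its $\mathcal H^A$ norm is $O(M^{2A})=O(N^\kappa)$. The function $\Pi_{M^2}H_0(\bar v)$ is annihilated by $\varphi_N$ for large $N$. Hence the difference $E$ between $\cN(v)$ and the terms $j\ge1$ of \eqref{poly} satisfies $|\tilde E(\xi)|\lesssim[\xi]^{-A-3}$. Let $b_{0,N}$ be $N$ times the restriction of $E$ to the support of $\varphi_N$. This support has $O(N^4)$ points, so $\|b_{0,N}\|_{\mathcal H^A}\lesssim1$. The Lipschitz bounds follow by differentiating the same formulas in $v$.
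\end{proof}

Put $c_0=1/(100J)$. We split $v=v^\flat+v^\sharp$ according to the two regions in the definition of the weight
\[
w(\xi)=\begin{cases}\jb n^{s_0},&|\sigma|<c_0\jb n^2\quad(\flat),\\ \jb n^{s_0-3\epsilon}|\sigma|^\epsilon,&|\sigma|\ge c_0\jb n^2\quad(\sharp).\end{cases}
\]
Note that
\begin{equation}\label{wb}
\jb n^{s_0-\epsilon}\lesssim w(\xi)\lesssim\jb n^{s_0}[\xi]^{3\epsilon}.
\end{equation}

\section{Problem set-up}\label{sec:set}

As in \cite{St,CKSTT}, if $\cL v=\cN(v)$, then
\begin{equation}\label{gauge}
u(t,x)=v\Big(t,\,x+\int_0^t\mathbf P_0F'(v(t'))\,dt'\Big)
\end{equation}
solves gKdV with the same datum. We therefore work with $v$.

The term $(j,N)$ of \eqref{poly} is multilinear in the inputs $b_{j,N},v,\dots,v$. In the notation \eqref{phi}, its symbol for $j\ge1$ is
\begin{equation}\label{symb}
\varphi_N(n_0,\phi)\,in_0\big(1-\#\{v\text{-inputs of frequency }n_0\}\big).
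\end{equation}
We regard the restriction $[\xi]\lesssim N^\kappa$ on the coefficient input as part of the symbol.

Let $T$ be small and $N_0=T^{-\theta/s_0}$. An interaction with $j\ge1$ is \emph{high-low} if $N_0\le N\le4|n_0|$ and all inputs but one have frequency at most $|n_0|^{1/4}$ in absolute value. The remaining input, the \emph{high} one, is then a $v$-input. If its frequency is $n_0-m$, the symbol is $\varphi_N\,in_0\mathbf 1_{m\ne0}$. For $m\neq0$ we have
\begin{equation}\label{res}
\sum_{j\ge1}n_j^3-n_0^3=-3mn_0^2\big(1+O(|n_0|^{-3/4})\big).
\end{equation}
Let $B(v)f$ be the sum of the high-low interactions, with $f$ in place of the high input, and let $R(v)=\cN(v)-B(v)v$. With $z$ the free solution, we consider
\begin{equation}\label{mod}
v=z+\cI\big(B(v)v+\chi_TR(v)\big).
\end{equation}
For $|t|\le T$ this says that $\cL v=\cN(v)$ and $v(0)=z(0)$.

Since $z^\sharp=0$, a solution satisfies $v^\sharp=\cL^{-1}[\cP(B(v)v+\chi_TR(v))]^\sharp$. We substitute this for the high input of $B$ and leave $v^\flat$ alone. The result is $v=z+\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
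\begin{align*}
\mathrm I&=\cI\chi_TR(v),&\mathrm{III}&=\cI B(v)\cL^{-1}\big[\cP\chi_TR(v)+(\cP-1)B(v)v\big]^\sharp,\\
\mathrm{II}&=\cI B(v)v^\flat,&\mathrm{IV}&=\cI B(v)\cL^{-1}\big[B(v)v\big]^\sharp.
\end{align*}

\subsection{A cancellation}\label{sec:can}
In IV, let $m$ and $m'$ be the total frequencies of the low inputs of the outer and the inner $B$, and let $N,N'$ be their indices. Consider the \emph{diagonal region}, where $m+m'=0$, all low frequencies are at most $|n_0|^{1/8}$ in absolute value, and so are all input modulations. There the intermediate modulation equals $3mn_0^2(1+O(|n_0|^{-3/4}))$. It is therefore of type $\sharp$, and the symbol of $B\cL^{-1}B$ is
\[
\varphi_N(n_0,0)\varphi_{N'}(n_0,0)\frac{i}{3m}+O(|n_0|^{-1/4}).
\]
Exchanging the two groups of low inputs, together with their indices, preserves the diagonal region and changes $m$ to $-m$. The first term thus sums to zero. We delete it from now on.

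\section{Estimates}\label{sec:est}

\subsection{Estimate of the normal form}
We describe a $k$-linear operator by its kernel $K(\xi_0;\xi_1,\dots,\xi_k)$, supported on $n_0=n_1+\dots+n_k$, where $\xi_0$ is the output. Put
\[
\lambda=\sigma_0-\phi,\qquad\Xi=\max_{0\le j\le k}[\xi_j],\qquad W=\frac{w(\xi_1)\cdots w(\xi_k)}{w(\xi_0)}.
\]
Let $G$ be the gain of the frequencies $(-n_0,n_1,\dots,n_k)$ and the modulations $(-\sigma_0,\sigma_1,\dots,\sigma_k,\lambda)$, with $\lambda$ loose.

\begin{lemma}\label{nf}
There is a countable family of operators $\cA_\iota$ of degree at most $2J+1$, independent of $F$, such that smooth solutions of \eqref{mod} satisfy
\begin{equation}\label{eq:nf}
v=z+\sum_\iota\cA_\iota(\cdots).
\end{equation}
Each input of $\cA_\iota$ is either $v$ or a coefficient $N^{-\kappa}b_{j,N}(v)$, and at least one is a coefficient. The kernels obey
\begin{equation}\label{ker}
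|K_\iota|\le\gamma_\iota\,\frac{G\,W\,\Xi^{-\delta}}{\jb{\sigma_0}\jb\lambda},\qquad\sum_\iota\gamma_\iota\lesssim T^c.
\end{equation}
\end{lemma}

\begin{proof}
We take the terms of I--IV with fixed indices $(j,N)$, or $(j,N,j',N')$. In all of them $N,N'\lesssim\Xi$ and $|\lambda|\lesssim\Xi^3$. Apply Lemma~\ref{lin}, and in III sum over the intermediate modulation. Each kernel is then bounded by
\[
a\,\jb{\sigma_0}^{-1}\jb\lambda^{-1}\qquad\text{or}\qquad a\,T^\theta\jb{\sigma_0}^{-1}\jb\lambda^{2\theta-1},
\]
the second form occurring for terms with $\chi_T$. In I and II, $a$ is the absolute value of the symbol, so $a\lesssim\jb{n_0}$. In III and IV we have $a\lesssim1$, because $\cL^{-1}$ gains $n_0^{-2}$. We claim that
\begin{equation}\label{goal}
a\lesssim GW\,\Xi^{-\epsilon/2},
\end{equation}
with an extra factor $N_0^{s_0/8}$ allowed for the terms with $\chi_T$.

This implies the lemma. For terms with $\chi_T$ we have $T^\theta N_0^{s_0/8}=T^{7\theta/8}$ and $\jb\lambda^{2\theta}\lesssim\Xi^{\epsilon/4}$. For the other terms $\Xi\gtrsim N_0$. In both cases we get \eqref{ker} with $T^c\,\Xi^{-2\delta}$ in place of $\gamma_\iota\Xi^{-\delta}$. The factor $\Xi^{-\delta}\lesssim(NN')^{-2\kappa}$ normalizes the coefficients and makes the constants summable.

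Let $N_{(2)}$ be the second largest of $\jb{n_1},\dots,\jb{n_k}$, or $1$ if $k=1$. By \eqref{wb},
\begin{equation}\label{W}
W\gtrsim N_{(2)}^{s_0/2}\,\Xi^{-4\epsilon}.
\end{equation}
If some modulation exceeds $\Xi^{5/2}$, then $G\ge\Xi^{5/4}$ and \eqref{goal} follows. So assume that none does. Then $\Xi\lesssim\jb{n_0}+N_{(2)}$.

\medskip
\noindent\textbf{Case 1:} terms containing $b_{0,N}$ or $\cP-1$. Here $\Xi\sim\jb{n_0}$ and $a\lesssim\jb{n_0}^{-1}$, which suffices.

\medskip
\noindent\textbf{Case 2:} the other terms of I and III. We have $a\lesssim G\,\Xi^\kappa$. This is clear in III. In I, either $-n_0$ is not simply paired, and $G\ge|n_0|$; or it is simply paired with a $v$-input, and \eqref{symb} vanishes; or it is simply paired with the coefficient, and $|n_0|\lesssim\Xi^\kappa$.

The interaction in $R$ has output frequency $n$ with $\jb n\sim\jb{n_0}$, and it is not high-low. So $|n|\lesssim N_0$, or two of its inputs exceed $|n|^{1/4}$, or its index exceeds $4|n|$. If only the last alternative holds, then $|\phi|\gtrsim|n|^3$ for that interaction, and by \eqref{res} some input has modulation $\gtrsim|n|^3$. In all cases
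\[
\jb{n_0}\lesssim N_0+N_{(2)}^4+\Xi^{5/6}.
\]
Hence $\Xi\lesssim N_0N_{(2)}^4$. Now \eqref{goal} follows from \eqref{W}, since $s_0\ge100\epsilon$.

\medskip
\noindent\textbf{Case 3:} II. Here $a\lesssim|n_0|\sim\Xi$ and $G\ge|n_0|$. The high input is of type $\flat$, so $W\gtrsim1$. If $\xi_0$ is of type $\sharp$, then $w(\xi_0)\lesssim|n_0|^{s_0-\epsilon/2}$ and $W\gtrsim\Xi^{\epsilon/2}$. If a low input has $|\sigma_j|\ge c_0\jb{n_0}^2$, then $W\gtrsim w(\xi_j)\gtrsim\Xi^\epsilon$. Otherwise $|\sigma_j|\le2c_0n_0^2$ for all $0\le j\le k$, and \eqref{res} gives $|\lambda|\ge2n_0^2$. Then $\lambda$ is dominant and $G\gtrsim\Xi^{3/2}$.

\medskip
\noindent\textbf{Case 4:} IV. Here $a\lesssim1$ and $\Xi\sim|n_0|$. In the diagonal region $a\lesssim\Xi^{-1/4}$ by Section~\ref{sec:can}. Outside it, either $m+m'\ne0$ and $G\ge|n_0|$, or an input modulation is large and $G\gtrsim\Xi^{1/16}$, or $N_{(2)}\gtrsim\Xi^{1/8}$. Together with \eqref{W}, each alternative gives \eqref{goal}.
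\end{proof}

\begin{remark}\label{abs}
For fixed $T$ and smooth inputs, all the sums above converge absolutely and have rapidly decreasing output. Indeed, $\widehat{\chi_T}$ and $\widehat\psi$ decrease rapidly, and a large index $N$ requires an input with $[\xi]\gtrsim N$. All kernels and cutoffs respect the symmetry $\xi\mapsto-\xi$, so real inputs give real outputs.
\end{remark}

\subsection{The counting estimate}
We use three arithmetic facts about integers bounded by $P$. Here $\beta>0$ is arbitrary.
\begin{enumerate}
\item[(A1)] If $x+y\ne0$, then $x+y$ and $x^3+y^3$ determine $x,y$ up to order. This follows from $4(x^3+y^3)=(x+y)^3+3(x+y)(x-y)^2$.
\item[(A2)] Given $x+y+z$ and $x^3+y^3+z^3$, there are $O(P^\beta)$ triples with $(x+y)(y+z)(z+x)\ne0$. This product is determined, and the divisor bound applies.
\item[(A3)] For nonzero integers $a,b,c$, the equation $ax^2+by^2=c$ has $O((|abc|P)^\beta)$ solutions \cite[Lemma 3.5]{VW}.
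\end{enumerate}

A \emph{diagram} is a finite oriented multigraph with a distinguished vertex $o$ and two kinds of edges. The frequency edges, forming a set $\cE$, do not meet $o$ and may be loops. The modulation edges, forming a set $\cM$, are not loops; those meeting $o$ are loose. A \emph{labelling} assigns integers $n_e$ to $e\in\cE$ and $\sigma_e$ to $e\in\cM$. A half-edge $h$ carries the label of its edge at the head, and minus that label at the tail. At every vertex we require
\begin{equation}\label{cons}
\sum_hn_h=0,\qquad\sum_hn_h^3+\sum_h\sigma_h=0.
\end{equation}
The identities at $o$ follow from the others by summation. For a vertex $p\ne o$, let $G_p$ be the gain of its half-edges.

\begin{lemma}\label{count}
Let $\cE_0\subset\cE$ contain no cycle. Prescribe the sizes $N_e$ of the $n_e$ and $L_e$ of the $\sigma_e$, and let $N_*$ be the largest. For every $\beta>0$,
\[
\sum_{\mathrm{labellings}}\ \prod_{p\ne o}G_p\lesssim N_*^\beta\prod_{e\in\cE\setminus\cE_0}N_e\prod_{e\in\cM}L_e,
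\]
with a constant depending only on $\beta$ and the diagram.
\end{lemma}

\begin{proof}
\textbf{Step 1: Separating opposite frequencies.} Divide the labellings into $O(1)$ classes according to the order of the $|n_h|$, the relations $n_h=\pm n_{h'}$ that hold, and the modulations that are dominant. Fix a class.

At each $p\ne o$, consider the largest frequency that is not simply paired. If it is nonzero and occurs equally often with both signs, move two half-edges of each sign to a new vertex, called a \emph{quartet}. Then move the remaining half-edges with opposite frequencies, two at a time, to new vertices called \emph{pairs}. What is left of $p$ is \emph{generic}: no two of its frequencies sum to zero. These moves preserve \eqref{cons}, create no cycle in $\cE_0$, and do not decrease $\prod G_p$. So we may assume that each $p\ne o$ is a pair, a quartet or generic.

\medskip
\noindent\textbf{Step 2: Narrow vertices.} At a generic vertex write the frequencies as $|n_1|\ge|n_2|\ge\cdots$, with sizes $N_1\ge N_2\ge\cdots$, and put $N_j=0$ if $n_j$ is absent. Let $L_p$ be the largest size of a modulation at $p$, or $1$ if there is none. Call $p$ \emph{narrow} if $L_p\ll N_1^2$ and $N_4\ll N_1$.

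Let $p$ be narrow and $m=n_1+n_2\ne0$. The numbers $m,n_3,n_4,\dots$ sum to zero, so the sum of their cubes is three times their third elementary symmetric function. Hence, by \eqref{cons},
\[
|m|N_1^2\lesssim L_p+|m|N_3N_4+N_3N_4N_5 .
\]
The first two terms can be absorbed on the left (compare \cite{CKSTT,CK}). It follows that $n_5$ is present, $|m|\ll N_5$ and $N_3\sim N_4$. At the cost of a logarithm we fix the size $\mu_p$ of $m$, and we put
\[
\bar\mu_p=\mu_pN_1^2/N_4^2,\qquad\text{so that}\qquad\mu_p\le\bar\mu_p\lesssim N_5 .
\]

For distinct $a,b\ge3$ put $m'=n_a+n_b$. Call $\{a,b\}$ \emph{special} if $m(n_1-n_2)^2+m'(n_a-n_b)^2=0$. In that case
\begin{equation}\label{special}
|m'|\gtrsim\bar\mu_p,\qquad\tfrac14(m^3+m'^3)+\sum_{j\ne1,2,a,b}n_j^3+\sum_h\sigma_h=0.
\end{equation}
We also fix which sets $\{a,b\}$ are special. Let $\cS$ be the resulting class of labellings.

\medskip
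\noindent\textbf{Step 3: Revealing the labels.} Order $\cM$ by increasing $L_e$, breaking ties arbitrarily. Let $C_1$ be a large constant. Call $e\in\cM$ \emph{cheap} if $\sigma_e$ takes at most $C_1L_e^{1/2}$ values on $\cS$ whenever we prescribe the earlier modulations and the frequencies of size at most $C_1L_e^{1/2}$. By \eqref{cons}, if $p$ is generic and $L_p\gtrsim N_1^2$, the last modulation edge at $p$ is cheap.

For a set $U$ of ``unknown'' edges, the \emph{cost} of $e\in U$ is the largest number of values its label can take on $\cS$ when all labels outside $U$ are prescribed. Start with $U$ consisting of $\cE$ and the cheap edges. Repeatedly remove an edge of least cost until $U$ is empty. Then $|\cS|$ is bounded by a constant times the product of these costs and of the $L_e$ for $e$ not cheap.

Let $Z=CN_*^\beta$ with $C$ large. For dyadic $M\ge1$, call a set $U$ occurring in this process \emph{stable} at scale $M$ if all its edges cost more than $ZM$. Let $Y(M)$ be the number of nonempty stable sets, that is, the number of removals of cost more than $ZM$. Then
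\begin{equation}\label{Sbound}
|\cS|\lesssim Z^{O(1)}\prod_{e\text{ not cheap}}L_e\ \prod_M2^{Y(M)}.
\end{equation}
Since $Y(M)=O(1)$, we may ignore the $O(1)$ scales that lie within a factor $C_2\gg C_1$ of one of the numbers $1,N_e,L_e^{1/2},\mu_p,\bar\mu_p$. Fix any other scale $M$. Comparisons with $M$ by $\ll$ or $\gg$ refer to this gap. Put
\[
U_M=\{e\in\cE:N_e>M\}\cup\{e\text{ cheap}:L_e>M^2\}.
\]
Every stable set is contained in $U_M$. Indeed, it contains no frequency edge of size at most $C_1M$. If it contained modulation edges with $L_e\le M^2$, the first of them would cost at most $C_1M$.

\medskip
\noindent\textbf{Step 4: A potential.} Let $U$ be stable or equal to $U_M$. Let $d_p$ and $d_p'$ count the frequency and modulation half-edges of $U$ at $p$. Call a narrow vertex \emph{active} if $\mu_p<M<\bar\mu_p$. At an active vertex, $U$ contains both or neither of $n_1,n_2$, because $m$ takes $O(M)$ values. Moreover $U_M$ contains $n_1,\dots,n_5$. Define
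\[
D_p=d_p+2d_p'-\mathbf 1_{\{p\text{ active},\ n_1\text{ unknown}\}},\qquad
\pi_p=\begin{cases}(D_p-4)_+,&p\ne o,\\(d_o'-2)_+,&p=o.\end{cases}
\]
These quantities increase with $U$. In the next two claims $U'\subset U$, the set $U'$ is stable, and $U$ is stable or equal to $U_M$. The \emph{drop} at $p$ is $\pi_p(U)-\pi_p(U')$.

\smallskip
\noindent\emph{Claim 1. If $p$ meets both $U'$ and $U\setminus U'$, the drop at $p$ is at least $1$. If it equals $1$, the half-edges of $U\setminus U'$ at $p$ are:
\textup{(a)} a single half-edge; or
\textup{(b)} $n_1,n_2$ at an active vertex; or
\textup{(c)} two frequencies at an active vertex with $D_p(U')=3$.}

\smallskip
At a pair or a quartet one label determines the others, so the hypothesis cannot hold there. At $o$ stability gives $d_o'(U')\ge2$, and the claim is clear. Let $p$ be generic. By \eqref{cons}, (A1) and (A2), stability forces $d_p+2d_p'\ge4$ in $U'$. If $D_p(U')\ge4$, the drop is $D_p(U)-D_p(U')$, and the claim follows.

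Otherwise $p$ is active and $D_p(U')=3$. The half-edges of $U'$ at $p$ are $n_1,n_2$ and either
\begin{enumerate}
\item[(i)] one modulation, or
\item[(ii)] two frequencies $n_a,n_b$.
\end{enumerate}
In (ii) the set $\{a,b\}$ is special. If it were not, each of the $O(M)$ values of $m$ would determine $m'\ne0$ and the nonzero number $m(n_1-n_2)^2+m'(n_a-n_b)^2$. By (A3) the cost of $n_1$ would be at most $ZM$.

It suffices to exclude $D_p(U)=4$. Once this is done the drop is $D_p(U)-4\ge1$, with equality only in cases (a) and (c). So suppose that $U$ has exactly one more half-edge at $p$, a frequency $n_c$.

In (i), $m$ determines $n_c$, so $U$ is not stable. Also $U\ne U_M$, since $d_p(U)=3$.

In (ii), substitute $m'=-m-n_c-\cdots$ into \eqref{special}. For given $m$ this is a cubic equation for $n_c$ with leading coefficient $\frac34$, so $U$ is not stable. If $U=U_M$, then $|n_c|\gg M$, while $m$ and the other frequencies in that equation are $\ll M$. Hence the last modulation edge $e$ at $p$ has $L_e\gtrsim|n_c|^3$. The equation determines $\sigma_e$ from $m$, earlier modulations, and frequencies of size $O(|n_c|)$. So $e$ is cheap and belongs to $U_M$. This contradicts $d_p'(U)=0$ and proves Claim 1.

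\smallskip
\noindent\emph{Claim 2. Let $\cK$ be the vertex set of a connected component of $U'$ with total drop at most $1$. If $U$ is stable, no edge of $U\setminus U'$ meets $\cK$. If $U=U_M$, no frequency edge of $U\setminus U'$ meets $\cK$.}

\smallskip
Suppose that $U\setminus U'$ meets $\cK$. By Claim 1 it does so at a single vertex $p$, as in (a), (b) or (c). Sum \eqref{cons} over $\cK$. The edges of $U'$ cancel. The two resulting identities involve only these one or two half-edges and labels outside $U$. By (A1) they determine those half-edges up to two choices. So $U$ is not stable.

Now let $U=U_M$. All frequencies outside $U$ are $\ll M$. The first identity therefore excludes a frequency in (a).

In (c), $d_p(U_M)\ge5$ forces alternative (ii) above. The first identity says that the sum of the two removed frequencies is $\ll M$. Then \eqref{cons} at $p$ gives $|m'|\lesssim M\ll\bar\mu_p$, contrary to \eqref{special}.

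In (b), we have
\[
|n_1^3+n_2^3|\sim\mu_pN_1^2=\bar\mu_pN_4^2\gg M^3.
\]
By the second identity, the last modulation edge $e$ with exactly one end in $\cK$ has $L_e\gtrsim N_1^2$. That identity determines $\sigma_e$ from earlier modulations and frequencies of size at most $N_1$. So $e$ is cheap. It lies in $U_M\setminus U'$ and meets $\cK$, which is impossible in case (b). This proves Claim 2.

\medskip
\noindent\textbf{Step 5: Summing over scales.} Let $\Psi(U)$ be the number of components of $U$ plus $\frac12\sum_p\pi_p(U)$. Let $U'\subsetneq U$ be stable. By Claim 2, each component of $U'$ either has drop at least $2$ or is a component of $U$. At least one component of $U$ is not a component of $U'$. Hence $\Psi(U')\le\Psi(U)-1$. It follows that $Y(M)\le\Psi(U')$, where $U'$ is now the first stable set.

Let $V_M$ be the set of vertices with $d_p\ge1$ or $d_p'\ge2$ in $U_M$. It contains all vertices of $U'$. Apply Claim 2 with $U=U_M$. Each component of $U'$ with drop at most $1$ contains a component of the graph $(V_M,\cE\cap U_M)$. That graph has at most $|V_M|-|\cE_0\cap U_M|$ components. Therefore
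\begin{align*}
Y(M)&\le|V_M|-|\cE_0\cap U_M|+\tfrac12\sum_p\pi_p(U_M)\\
&=|(\cE\setminus\cE_0)\cap U_M|+2|\cM\cap U_M|-\sum_py_p(M),
\end{align*}
where $y_p=\frac12d_p+d_p'-\mathbf 1_{V_M}(p)-\frac12\pi_p$ is evaluated at $U_M$. Inserting this into \eqref{Sbound} gives
\[
|\cS|\lesssim Z^{O(1)}\prod_{\cE\setminus\cE_0}N_e\prod_{\cM}L_e\ \prod_p2^{-\sum_My_p(M)}.
\]

By \eqref{cons} and the choice of $M$, we never have $d_p=1$. Direct evaluation now gives $y_p\ge0$ for all $p$, and $y_o\ge\frac12d_o'$. For $p\ne o$ it gives $y_p\ge1$ if $d_p\ge4$ or $d_p'\ge1$, and $y_p=\frac32$ if $p$ is active. So $2^{\sum_My_p(M)}$ is bounded below, up to a constant, by
\begin{itemize}
\item $N_1$, at a quartet or when $N_4\gtrsim N_1$;
\item $L_p^{1/2}$, when $L_p\gtrsim N_1^2$, since the last modulation edge is cheap;
\item $N_4(\bar\mu_p/\mu_p)^{1/2}=N_1$, at a narrow vertex.
\end{itemize}
Finally, a dominant edge $e$ is the last one at its vertex and is cheap. Through $y_o$ it contributes a further factor $L_e^{1/4}$. Altogether $\prod_p2^{\sum_My_p(M)}\gtrsim\prod_{p\ne o}G_p$. Since $\beta$ is arbitrary, the lemma follows.
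\end{proof}

\subsection{Estimate of the trees}
Let $z_\Lambda$ be the free solution with datum $\varrho(D/\Lambda)u_0$. A \emph{tree} is a finite composition of operators $\cA_{\iota(p)}$, one for each vertex $p$. Each terminal input is either a \emph{leaf}, where we insert $z_\Lambda$, or a \emph{port}, which is left open. In the Fourier expansion every edge $e$ has a label $\xi_e$, and $\xi_0$ is the label of the root edge. We allow a deterministic multiplier $\vartheta$, depending on all labels, with
\begin{equation}\label{mult}
|\vartheta|\le\prod_e[\xi_e]^{2\delta'},\qquad\delta'=\frac\delta{8J+8}.
\end{equation}
Since a vertex has at most $2J+2$ edges, $|\vartheta|\le\prod_p\Xi_p^{\delta/2}$. This defines a random multilinear operator $\cT_\Lambda$ acting on the ports.

\begin{lemma}\label{tree}
Let $\|\cT_\Lambda\|$ be the norm from $\mathcal H^{A-4}\times\dots\times\mathcal H^{A-4}$ to $X$. There is a limit $\cT_\infty$, independent of $\varrho$, such that for $q\ge2$
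\[
\Big\|\sup_\Lambda\big(\|\cT_\Lambda\|+\Lambda^c\|\cT_\Lambda-\cT_\infty\|\big)\Big\|_{L^q(\mathbb P)}\lesssim q^C\prod_p\gamma_{\iota(p)}.
\]
The constants depend on the tree only through its number of vertices. The same bound, without the product, holds for $z_\Lambda$ in $X$.
\end{lemma}

\begin{proof}
Fix $(t,x)$. Insert $[\xi_j]^{4-A}\e_{\xi_j}$ into the $j$th port, apply $\jb{D_{t,x}}^{2\nu}\jb{D_x}^s$, and evaluate at $(t,x)$. This gives a sequence $\mathbf Y(t,x)$ indexed by the port labels $(\xi_j)$. We first show that
\begin{equation}\label{second}
\E\|\mathbf Y(t,x)\|_{\ell^2}^2\lesssim\prod_p\gamma_{\iota(p)}^2 .
\end{equation}
In \eqref{ker}, the weights $w$ cancel on internal edges. The remaining weights are as follows.
\begin{itemize}
\item At the root, the derivatives divided by $w(\xi_0)$ give $O([\xi_0]^{6\nu})=O([\xi_0]^{\delta/4})$.
\item A leaf has modulation zero and weight $|a_n|w(n,0)\lesssim\jb n^{-1/2-c}$.
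\item A port has weight $[\xi]^{4-A}w(\xi)\lesssim[\xi]^{-2}\lesssim\jb n^{-1/2}\jb\sigma^{-1/2}$.
\end{itemize}

Expand the square, reverse the signs of the labels in the conjugate copy of the tree, and apply Wick's formula with $\E g_ng_{n'}=\mathbf 1_{n+n'=0}$. Each pairing of the leaves gives a diagram on the vertices of the two copies and $o$:
\begin{itemize}
\item Each internal edge gives a frequency edge and a modulation edge. So does each port, joined to its copy.
\item Each pair of leaves gives a frequency edge.
\item The pairing forces the two root frequencies to agree. They form one frequency edge joining the two root vertices.
\item The two root modulations, and the variable $\lambda$ of each vertex, are joined to $o$.
\end{itemize}
The identities \eqref{cons} hold by \eqref{phi} and the definition of $\lambda$. Let $\cE_0$ consist of the internal frequency edges and the root frequency edge. It contains no cycle.

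For prescribed sizes, each labelling contributes at most a constant times
\[
\prod_{p\ne o}\gamma_{\iota(p)}G_p\,\Xi_p^{-\delta/4}\prod_{\cE\setminus\cE_0}N_e^{-1}\prod_{\cM}L_e^{-1}.
\]
All sizes are $O(\max_p\Xi_p^3)$, so $\prod_p\Xi_p^{-\delta/4}\lesssim N_*^{-\delta/12}$. By Lemma~\ref{count} with $\beta=\delta/24$, the sum over labellings and then over sizes converges. This proves \eqref{second}.

The sequence $\mathbf Y$ is a polynomial of bounded degree in the Gaussians. By hypercontractivity \cite[Chapter 5]{Ja} and Minkowski's inequality, its norm in $L^q(\mathbb P\otimes dt\,dx;\ell^2)$ is $O(q^C\prod\gamma_{\iota(p)})$. Cauchy--Schwarz in the port labels, and the embedding $W^{2\nu,q}(\T^2)\subset C^\nu$ for large $q$, give the same bound for $\|\cT_\Lambda\|$ in $L^q(\mathbb P)$.

Let $\Lambda<\Lambda'$. In $\cT_\Lambda-\cT_{\Lambda'}$, the difference of the cutoffs is $O(\Lambda^{-c}\prod_{\rm leaves}\jb n^c)$, which the leaf weights absorb. The same is true for two different cutoffs $\varrho$. So the limit exists, does not depend on $\varrho$, and is approached at the rate $\Lambda^{-c}$ in every $L^q$. Summing $q$th powers over $\Lambda$, with $q$ large, gives the bound on the supremum with a smaller $c$. For $z_\Lambda$, the analogue of \eqref{second} follows from $\sum|a_n|^2\jb n^{2s_0}<\infty$.
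\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:pf}

\noindent\textbf{The expansion.} Put $\eta=\delta'/A$ and fix an integer $D\ge A/(\eta\delta')$. Equation \eqref{eq:nf} writes $v-z$ as a sum of trees with one vertex. Coefficient inputs will always remain ports. We call the other inputs $v$-edges, and give the root edge depth zero.

Suppose we have a tree whose $v$-ports all have depth $d$. Let $P_d$ be the product of $[\xi_e]$ over the $v$-edges of depth $d$, an empty product being $1$. We stop on the part where $P_d\le[\xi_0]^\eta$. On the other part, if $d<D$, we substitute \eqref{eq:nf} into all the $v$-ports and continue. We obtain
\[
v=z+S(v)+r,\qquad r=Q_0(v),
\]
where $S$ collects the stopped trees, and $Q_0$ consists of the trees with $P_d>[\xi_0]^\eta$ for all $1\le d\le D$. Now substitute $v=z+S(v)+r$ into the $v$-ports of $Q_0$, and call the result $Q(v,r)$. Smooth solutions of \eqref{mod} thus give solutions of
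\begin{equation}\label{system}
v=z+S(v)+Q(v,r),\qquad r=Q(v,r).
\end{equation}
Both $S$ and $Q$ are sums of trees with a bounded number of vertices. Their ports contain $v$, $r$, or coefficients $N^{-\kappa}b_{j,N}(v)$.

In a stopped tree, $\prod_{v\text{-ports}}[\xi_e]^A\le[\xi_0]^{\delta'}$. Putting this factor into $\vartheta$ allows us to measure $v$ in $L^2(\T^2)\supset X$ instead of $\mathcal H^A$. The same applies to the stopped trees inside $Q$, whose root edges are distinct. In the trees of $Q$ we also have
\[
[\xi_0]^A\le(P_1\cdots P_D)^{\delta'}.
\]
Putting $[\xi_0]^A$ into $\vartheta$ as well allows us to measure the output in $\mathcal H^A$. The resulting multipliers satisfy \eqref{mult}.

Let $Z_T$ be the sum, over all these trees, of the supremum in Lemma~\ref{tree}. It does not depend on $F$. By \eqref{ker}, $\|Z_T\|_{L^q}\lesssim q^CT^c$. Hence, after decreasing $c$,
\[
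\mathbb P(Z_T>T^c)\le\exp(-T^{-c})
\]
for small $T$. By Borel--Cantelli, almost surely $Z_T\le T^c$ for all small dyadic $T$. Also $R:=1+\sup_\Lambda\|z_\Lambda\|_X$ is almost surely finite.

\medskip
\noindent\textbf{The fixed point.} Consider real pairs $(v,r)$ with $\|v-z_\Lambda\|_X+\|r\|_{\mathcal H^A}\le1$. By Lemma~\ref{taylor}, the maps $S$ and $Q$ take this ball to $X$ and $\mathcal H^A$ respectively. Their size and Lipschitz constant are at most
\begin{equation}\label{small}
C\,Z_T\big(R+\|F\|_{C^{J'}([-CR,CR])}\big)^C.
\end{equation}
Choose $T$ so that this quantity is much smaller than $1$, even when the norm of $F$ is tripled. Then \eqref{system} has a unique solution $(v_\Lambda,r_\Lambda)$ in the ball, for each $\Lambda\le\infty$. The solution depends continuously on $F\in C^{J'}([-CR,CR])$. The difference bound in Lemma~\ref{tree} gives $\|v_\Lambda-v_\infty\|_X\lesssim\Lambda^{-c}$.

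If $F$ is a polynomial, \eqref{small} is at most $C_FZ_TR^{C_F}$. By the moment bounds for $Z_T$ and $R$, it is small outside an event of probability $\exp(-T^{-c})$.

\medskip
\noindent\textbf{The fixed point solves the equation.} Let $\Lambda<\infty$, and suppose first that $F$ is a polynomial. Replace $F$ by $\zeta F$, with $\zeta\in(-2,2)$. The right side of \eqref{system} is then a continuous polynomial in $(\zeta,v,r)$, and $S,Q$ are divisible by $\zeta$. By the analytic implicit function theorem, the fixed point $(v^\zeta,r^\zeta)$ is real analytic in $\zeta$. Its Taylor series at $0$ is the unique formal power series solution of \eqref{system}.

Equation \eqref{mod}, with $\zeta F$, also has a formal solution, whose coefficients are smooth. By Remark~\ref{abs}, the substitutions leading to \eqref{system} are valid at each order in $\zeta$. So this formal solution is the Taylor series of $v^\zeta$. Consequently the analytic functions
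\[
\zeta\mapsto\cL v^\zeta-\zeta\cN(v^\zeta)\in\mathcal D'((-T,T)\times\T),\qquad\zeta\mapsto v^\zeta(0)-z_\Lambda(0)
\]
vanish to infinite order at $0$. They therefore vanish at $\zeta=1$.

For general $F$, approximate by polynomials in $C^{J'}([-CR,CR])$. The fixed points converge uniformly. So again $\cL v_\Lambda=\cN(v_\Lambda)$ on $(-T,T)$, with the correct datum.

\medskip
\noindent\textbf{Conclusion.} For $\Lambda<\infty$ the leaves have bounded frequencies, so in each tree $\jb{n_0}\lesssim_\Lambda\prod_{\rm ports}[\xi_e]$. Lemma~\ref{tree} only requires ports in $\mathcal H^{A-4}$. Hence, almost surely, $\jb{D_x}^4S$ also maps into $X$. It follows that $v_\Lambda\in C_tH^4_x$.

The function $u_\Lambda$ given by \eqref{gauge} is thus a solution of gKdV in $C([-T,T];H^4)$. By the classical uniqueness and persistence of regularity for such solutions \cite{Ka}, it is the smooth solution with datum $\varrho(D/\Lambda)u_0$.

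Since $v_\Lambda\to v_\infty$ in $X$, the translations in \eqref{gauge} converge uniformly in time. So $u_\Lambda$ converges uniformly and in $C([-T,T];H^s)$. Then $F(u_\Lambda)$ converges uniformly, and the limit $u$ solves \eqref{gkdv} in distributions. Finally, the system \eqref{system} for $\Lambda=\infty$ does not involve $\varrho$. Taking a dyadic $T$ that is small enough for two given cutoffs shows that they give the same $u$ on $[-T,T]$. \qed

\end{document}
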